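\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
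\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[Closed geodesics and the structure of Selmer groups]{Closed geodesics and the structure of Selmer groups over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication and let $\chi$ be a ring class character of a real quadratic field $K$. Assuming that Darmon points are global, Longo, Rotger and Vigni showed that the $\chi$-part of the $p$-Selmer group of $E$ vanishes for almost all $p$ when $L_K(E,\chi,1)\neq0$. For $\chi^2\neq1$ and $p$ outside an explicit finite set, we determine all the elementary divisors of the twisted $p^\infty$-Selmer group in terms of periods along closed geodesics. In particular, its length is at most twice the valuation of the algebraic part of $L_K(E,\chi,1)$, as the Birch and Swinnerton-Dyer conjecture predicts. The structure theorem holds in any rank, provided that the derived periods do not all vanish. No conjecture on Darmon points is used.
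\end{abstract}

\maketitle

\section{Introduction}

This article has three aims. The first is to construct an Euler system over ring class fields of a real quadratic field, to take the place of the conjecturally global Darmon points. The second is to prove a reciprocity law relating it to periods along closed geodesics. The third and main one is to deduce from this law the exact structure of twisted Selmer groups. We start with the background.

Let $E_{/\Q}$ be an elliptic curve of conductor $N$ without complex multiplication, with newform $f=\sum a_nq^n$, and let $K$ be a real quadratic field of discriminant $\delta_K$. In this introduction we suppose that $N=DM$, where $D$ is a square-free product of an even number of inert primes and the primes dividing $M$ are split. Let $H_c$ be the narrow ring class field of conductor $c$ prime to $N$, and let $\chi$ be a primitive character of $G_c=\Gal(H_c/K)$. Oriented optimal embeddings give closed geodesics $\gamma_\sigma$, for $\sigma\in G_c$, on the Shimura curve $X_0^D(M)$. Take a generator of the eigenspace of complex conjugation on $H^1(E(\C),\Z[1/2])$ that matches the parity of $\chi$, and pull it back to a class $\omega$ by a parametrization $J_0^D(M)\to E$. The \emph{algebraic part} of the central value is
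\[ \cL_K(E,\chi,1):=\sum_{\sigma\in G_c}\chi^{-1}(\sigma)\,\omega(\gamma_\sigma). \]
It is non-zero exactly when $L_K(E,\chi,1)$ is (\cite[\S4.5]{LRV}, \cite{CST}).

Extending work of Bertolini, Darmon and Dasgupta (\cite{BDD}), Longo, Rotger and Vigni proved a congruence modulo $p$ between this number and a combination of Darmon points (\cite[Theorem 1.1]{LRV}). Assuming that these points are global, they deduced that the $\chi$-part of $\Sel_p(E/H_c)$ vanishes when $p$ is prime to $\cL_K(E,\chi,1)$ and avoids a further finite set (\cite[Theorem 1.2 and \S8.5]{LRV}). Later Darmon and Rotger used diagonal cycles to show that $L_K(E,\chi,1)\neq0$ implies $E(H_c)^\chi=0$, subject to the non-vanishing of an auxiliary twist (\cite{DR}; see also \cite{BSV}). If the $L$-function of $E$ over a subfield of $H_c$ is non-zero at $1$, one can also work with Shimura curves over totally real fields (\cite{Ne}), but this does not isolate a single character. All of these are vanishing or finiteness results. Our concern is the size and the structure of the Selmer group when it is not zero.

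Let $\W$ be the completion of $\Z[\chi]$ at a prime $\p$ above $p$, with normalized valuation $\ord$. Write $\Sel_{\p^\infty}(E,\chi)$ for the Bloch--Kato Selmer group of $E[p^\infty]\otimes\W(\chi^{-1})$ over $K$. If $p\nmid|G_c|$ this is $\Sel_{p^\infty}(E/H_c)\otimes_\chi\W$. The following conditions are in force until \S\ref{applications}.

\begin{ass}\label{ass}
\begin{enumerate}
\item $p\nmid6Nc\delta_K$;
\item the representation $G_\Q\to\GL_2(\F_p)$ on $E[p]$ is surjective;
\item $\chi^2\not\equiv1\pmod\p$.
\end{enumerate}
\end{ass}

For $\chi^2\neq1$ these conditions exclude finitely many primes. The prime $p$ may be supersingular or anomalous, and it may divide $|G_c|$, the degree of the parametrization or $\cL_K(E,\chi,1)$.

In \S\ref{admissible} we define \emph{$k$-admissible} integers $m$, which are certain square-free products of primes split in $K$. Each prime $\ell\mid m$ comes with a homomorphism $\log_\ell:G_{cm}\to\Z/p^k\Z$. The geodesics of conductor $cm$ then give a \emph{derived value}
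\[ \cL^{(m)}=\sum_{\sigma\in G_{cm}}\chi^{-1}(\sigma)\,\omega(\gamma_\sigma)\prod_{\ell\mid m}\log_\ell(\sigma)\in\W/p^k\W. \]
Our reciprocity law, stated precisely in Theorem \ref{KS}, is the following.

\begin{theorem}\label{rec-intro}
There are a finite extension $\cO$ of $\W$ and a non-zero $C\in\cO$ with the following property. For every $k$ there is a Kolyvagin system of global classes $\kappa(m)\in H^1(K,E[p^k]\otimes\cO(\chi^{-1}))$ whose singular parts at $p$ satisfy $\partial_p\kappa(m)=C\cdot\cL^{(m)}$.
\end{theorem}

For $r\geq0$ put
\begin{equation}\label{dr}
d_r:=\liminf_{k\to\infty}\ \min\bigl\{\ord\cL^{(m)}\bigm|\text{$m$ is $k$-admissible with at most $r$ prime factors}\bigr\},
\end{equation}
where the valuation on $\W/p^k\W$ is truncated at $\ord p^k$. Thus $d_0=\ord\cL_K(E,\chi,1)$ and $d_0\geq d_1\geq\dots\geq0$. Let $d_\infty$ be the limit of this sequence. Our main result is

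\begin{theorem}\label{main}
Suppose that $d_r$ is finite for some $r$, and let $r_0$ be the least such $r$. Then
\[ \Sel_{\p^\infty}(E,\chi)\simeq\bigl(\W[1/p]/\W\bigr)^{2r_0}\oplus\bigoplus_{r\geq r_0}\bigl(\W/\p^{\,d_r-d_{r+1}}\bigr)^2. \]
\end{theorem}

In analytic rank zero the hypothesis holds with $r_0=0$, and we obtain

\begin{corollary}\label{bound}
If $L_K(E,\chi,1)\neq0$ then
\[ \len_\W\Sel_{\p^\infty}(E,\chi)=2\bigl(\ord\cL_K(E,\chi,1)-d_\infty\bigr)\leq2\ord\cL_K(E,\chi,1). \]
\end{corollary}

Suppose that the parametrization is optimal and that $p$ divides no Tamagawa number at a prime dividing $M$. Then the Birch and Swinnerton-Dyer conjecture predicts that the bound is attained, that is, that $d_\infty=0$. We do not prove this, nor do we prove that $d_\infty$ is finite when $L_K(E,\chi,1)=0$. Both statements are analogues of Kolyvagin's conjecture on Heegner points.

The proof has four steps. First, intersection numbers of geodesics are the Fourier coefficients of sums of products $gh$ of weight one theta series (Section \ref{theta-sec}). This extends an identity of Darmon, Harris, Rotger and Venkatesh (\cite{DHRV}). Second, $g$ and $h$ give torsion points on modular Jacobians (Section \ref{wt1-sec}). Third, we take cup products of these points, as Kato does with Siegel units (\cite{Ka}), and compute their singular parts at $p$ by means of Hilbert symbols (Section \ref{rec-sec}). The resulting classes are a version of those of \cite{DR}, and the auxiliary character of opposite parity also comes from there. Varying theta series to obtain an Euler system at split primes, in the sense of Jetchev, Nekov\'a\v r and Skinner, was done for imaginary quadratic fields in \cite{ACR} and \cite{CD}.

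The fourth step is a descent (Section \ref{descent-sec}). It builds on Kolyvagin (\cite{Ko}), Mazur and Rubin (\cite{MR}) and Howard (\cite{Ho}), and the shape of Theorem \ref{main} is that of \cite{Ko}, \cite{Ku} and \cite{Ki}. Derivatives of geodesic cycles were first studied by Darmon (\cite{Da}). We have no control on the constant $C$, which involves an auxiliary $L$-value and several local factors. The point of the descent is that it gives an exact formula for every $m$, so that $C$ cancels when two values of $m$ are compared.

When $D>1$, the existence of the auxiliary character relies on the recent proof of Goldfeld's conjecture in the preprint \cite{OA}. It is used only to find one suitable quadratic twist in Proposition \ref{aux}. For $D=1$ we give a direct argument.

\vskip2mm
\noindent\emph{Notation and conventions.} We fix embeddings of $\bar\Q$ into $\C$ and $\bar\Q_p$, the latter inducing $\p$. The non-trivial automorphism of $K$ is $\tau$, the norm of $K$ is $\Nm$, and $\eta_K$ is the quadratic character of $K$. Hecke characters of finite order are identified with Galois characters, with uniformizers going to arithmetic Frobenius elements. The ring $\cO$ is the ring of integers of a sufficiently large finite extension of $\W[1/p]$. A \emph{constant} is a non-zero element of $\cO[1/p]$ that does not depend on the integers $k$, $m$, $n$ used below. Cusp forms $F$ of weight $2$ are identified with differentials $F\,dq/q$, and $(V_dF)(q):=F(q^d)$. The degeneracy maps $z\mapsto z$ and $z\mapsto\ell z$ at a prime $\ell$ are $\pi_1$ and $\pi_2$.

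\section{Algebraic parts of special values and an auxiliary character}

\subsection{Geodesic cycles}\label{cycles}

From now on we drop the condition on the factorization of $N$. We assume only that $(c,N)=1$ and that $L_K(E,\chi,s)$ has sign $+1$. Let $\pi$ be the automorphic representation of $f$. For a prime $v$ put
\[ \varepsilon_v(\chi):=\eta_{K,v}(-1)\,\varepsilon(1/2,\pi_v\otimes\Ind\chi_v). \]
This is $1$ if $v$ splits or $v\nmid N$. Let $B$ be the indefinite quaternion algebra ramified at the primes with $\varepsilon_v(\chi)=-1$, and fix an embedding $K\subset B$. A subscript $+$ denotes elements of positive norm.

For a compact open subgroup $\cU=\prod\cU_v\supset\hat\Z^\times$ of $\hat B^\times$, let $X_\cU$ be the compactification of $B_+^\times\backslash\mathcal H\times\hat B^\times/\cU$. Let $\mathfrak c\subset\mathcal H$ be the geodesic stable under $K_+^\times$, with a fixed orientation. For $b\in\hat B^\times$, the quotient of $\mathfrak c\times\{b\}$ by $K_+^\times\cap b\,\cU b^{-1}$ is a closed geodesic $\gamma(b)$ on $X_\cU$. If $\chi'$ is a character of $G(b):=K_+^\times\backslash\hat K^\times/(\hat K^\times\cap b\,\cU b^{-1})$, set
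\[ Z(b,\chi'):=\sum_{t\in G(b)}\chi'(t)^{-1}\gamma(tb)\in H_1(X_\cU,\bar\Q). \]
Complex conjugation acts on this cycle by a sign, which changes with the parity of $\chi'$ (cf. \cite[\S4.4]{LRV}). Let $\epsilon$ be the sign attached to $\chi$. The $f$-isotypic part of $\varinjlim H^1(X_\cU,\bar\Q)$ is the sum of two eigenspaces $\Pi^\pm$, and each is an irreducible representation of $\hat B^\times$.

We use the following theorem of Waldspurger, with local complements due to Tunnell, Saito, Gross and Prasad (see \cite{Wa}, \cite{CST}).

\begin{theorem}\label{wald}
Let $\chi'$ be a ring class character. Some cycle $Z(b,\chi')$ has non-zero $f$-component if and only if $L_K(E,\chi',1)\neq0$ and $\varepsilon_v(\chi')=\varepsilon_v(\chi)$ for all $v$. In that case, at a prime $v$ where $E$, $K$ and $\chi'$ are unramified, one may take $b_v=1$ and take for $\cU_v$ any maximal compact subgroup containing $\cO_{K,v}^\times$.
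\end{theorem}

Fix $\cU$ such that $\chi$ factors through $G(1)$ and $\cU_p$ is maximal and contains $\cO_{K,p}^\times$. Fix also a class $\omega\in H^1(X_\cU,\Z[1/2])\cap\Pi^\epsilon$, and put $\cL:=\omega(Z(1,\chi))$. We shall prove Theorems \ref{rec-intro} and \ref{main} for every such pair $(\cU,\omega)$, with $d_0=\ord\cL$. The setting of the introduction is the case where $\cU$ comes from an Eichler order of level $M$.

\subsection{A character of opposite parity}

\begin{proposition}\label{aux}
There is a ring class character $\chi'$, unramified at $p$ and of parity opposite to that of $\chi$, such that some $Z(b,\chi')$ has non-zero $f$-component. If $p=\wp\bar\wp$ splits in $K$, we may require that $\chi'(\wp)\neq\chi(\wp)^{\pm1}$.
\end{proposition}

\begin{proof}
Suppose first that $B$ is a division algebra. We look for $\chi'=\eta\circ\Nm$ with $\eta$ quadratic. Put $e_v(\eta):=\eta_v(-1)\varepsilon(1/2,\pi_v\otimes\eta_v)$. Then $\varepsilon_v(\chi')=e_v(\eta)e_v(\eta\eta_K)$, and the twist $E^\eta$ has root number $-\eta_\infty(-1)\prod_{v\mid N}e_v(\eta)$.

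Prescribe $\eta_\infty$ and an unramified $\eta_p$ so that the conditions on the parity and at $p$ hold. At a non-split $v\mid N$ the character $\chi_v$ is unramified and trivial on $\Q_v^\times$, so we can prescribe $\eta_v$ with $\eta_v\circ\Nm=\chi_v$. At split $v\mid N$ take $\eta_v=1$. Then $\varepsilon_v(\chi')=\varepsilon_v(\chi)$ for all $v$, and $E^\eta$ and $E^{\eta\eta_K}$ have the same root number. Multiplying $\eta_v$ by $\eta_{K,v}$ at one prime ramified in $B$ changes this root number, so we may assume it is $+1$.

These conditions define a set of twists of positive density. By \cite[Theorem 1.2]{OA}, for every elliptic curve over $\Q$ the quadratic twists of analytic rank $0$ and those of analytic rank $1$ each have density $1/2$. Applying this to $E$ and $E^{\eta_K}$, as in \cite{Di}, we find $\eta$ in our set with $L(E^\eta,1)L(E^{\eta\eta_K},1)\neq0$. Now use Theorem \ref{wald}.

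Suppose next that $B=\mathrm M_2(\Q)$, with $\sqrt{\delta_K}$ embedded as $J_0=\smallmat0{\delta_K}10$. Take a non-zero $\cU_p$-invariant vector in $\Pi^{-\epsilon}$. If $p$ splits, apply to it $(t_\wp-\chi(\wp))(t_\wp-\chi(\wp)^{-1})$, where $t_\wp\in K_p^\times$ is a uniformizer at $\wp$. The result $\omega'$ is non-zero, because the forms $V_{p^i}f$ are linearly independent. It has a level $\cU'$ with $\cU'_p\supset\cO_{K,p}^\times$. It suffices to find $b$ with $b_p=1$ and $\omega'(\gamma(b))\neq0$. Indeed, Fourier inversion on $G(b)$ then gives $\chi'$ with $\omega'(Z(b,\chi'))\neq0$, and $t_\wp$ acts on this period through $\chi'(\wp)$.

After a translation away from $p$, we may assume that $\omega'$ is non-zero on $\mathcal H\times\{1\}$. There it is represented by a $\Gamma(h)$-invariant harmonic form $d\Phi$, where
\[ \Phi(z)=\sum_{n\neq0}c_n\,e^{2\pi(in\operatorname{Re}z-|n|\operatorname{Im}z)/h},\qquad c_n\ll|n|^{-1/2+o(1)}. \]
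A matrix $J\in B$ with $J^2=\delta_K$ that is $p$-adically close to $J_0$ is conjugate to $J_0$ under $B_+^\times\cap\cU'_p$, by Skolem--Noether and weak approximation. So we need a hyperbolic $\gamma\in\Gamma(h)\cap\Q[J]$, for such a $J$, with non-zero period $\Phi(\gamma z)-\Phi(z)$.

Fix a unit $u=x+y\sqrt{\delta_K}$ of norm $1$ with $y>0$ and $x-1,y\in h\Z$. Let $h'=hp^s$ with $s$ large. Fix a split prime $l\nmid2h'y$ and an embedding $K\subset\Q_l$. Consider the powers of $u$ that are congruent to $u$ modulo $h'y\Z[\sqrt{\delta_K}]$. Their closure in $\Z_l^\times$ contains a residue class $a_0+l^{r_0}\Z_l$. Take $r$ large with $l^r\equiv1\pmod{h'}$, and put $Q=yl^r$. For an integer $a$ in this residue class with $a\equiv x\pmod{h'y}$, choose one of these powers $u'$ with $u'\equiv a\pmod{l^r}$, and put $d=\Tr u'-a$. Then $d\equiv x\pmod{h'y}$ and $ad\equiv1\pmod{l^r}$. Hence
\[ \gamma=\begin{pmatrix}a&(ad-1)/Q\\Q&d\end{pmatrix} \]
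is integral and congruent to $x+yJ_0$ modulo $h'$. It has eigenvalue $u'$, so it is of the required kind if $s$ is large. Its period is
\[ \Phi(a/Q+iQ^{-3/2})-\Phi(-d/Q+iQ^{-1/2}). \]
As in \cite{LR}, we average. Choose $n_0$ with $c_{n_0}\neq0$, multiply by $e^{-2\pi in_0a/hQ}$, and average over the allowed classes of $a$ modulo $l^r$. In the first term only the $n\equiv n_0\pmod{l^{r-r_0}}$ survive, and we get $c_{n_0}+O(Q^{-1/4+o(1)})$. In the second term each exponential averages to $O(Q^{-1/2})$, uniformly in $n$, by the bound for Kloosterman sums. So that term is $O(Q^{-1/4+o(1)})$. For large $r$ some period is therefore non-zero.
\end{proof}

We fix such a character $\chi'$.

\section{Admissible primes and theta series}\label{theta-sec}

\subsection{Admissible primes}\label{admissible}

Let $N_0$ be a sufficiently divisible multiple of $2Nc\delta_K$ that is prime to $p$. We require that $\cO_K[1/N_0]$ be principal, that $\cU_v$ be maximal and contain $\cO_{K,v}^\times$ for $v\nmid N_0$, and that Proposition \ref{theta} below hold.

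\begin{definition}
A prime $\ell\nmid N_0p$ is \emph{$k$-admissible} if
\begin{enumerate}
\item $\ell$ splits completely in the narrow ray class field of $K$ of conductor $N_0$;
\item $\ell$ splits completely in the field obtained by adjoining to $K$ all $p^{2k}$-th roots of all units of $\cO_K[1/N_0p]$;
\item the $p$-primary part of $E(\F_\ell)$ is cyclic of order $p^k$.
\end{enumerate}
\end{definition}

For such a prime write $\ell=\lambda\bar\lambda$, and let $\Delta_\ell=\langle\sigma_\ell\rangle$ be the quotient of $\F_\ell^\times$ of order $p^{2k}$. By condition (2) there is a unique idele class character $\xi_\ell$ of $K$ with values in $\Delta_\ell$ that is unramified outside $\lambda$, is trivial at the places above $N_0p\infty$, and is the natural projection on $\cO_{K,\lambda}^\times$.

A square-free product $m$ of $k$-admissible primes is \emph{$k$-admissible}, or simply admissible, if $\xi_\ell$ is trivial on $(K\otimes\Q_{\ell'})^\times$ for all distinct primes $\ell,\ell'\mid m$. In that case put
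\[ \Delta_m:=\prod_{\ell\mid m}\Delta_\ell,\qquad\Lambda_m:=\cO[\Delta_m],\qquad\xi_m:=\prod_{\ell\mid m}\xi_\ell,\qquad\Xi_m:=\xi_m/\xi_m^\tau. \]
Then $\Xi_m$ is a ring class character of conductor $m$.

\subsection{Derived values}

Identify $B_\ell$ with $\mathrm M_2(\Q_\ell)$ so that $K_\lambda\times K_{\bar\lambda}$ is the diagonal and $\cU_\ell=\GL_2(\Z_\ell)$. Let $b_m\in\hat B^\times$ be $\smallmat1{1/\ell}01$ at each $\ell\mid m$ and $1$ elsewhere. Define
\[ \cL_m:=\sum_{t\in G(b_m)}(\chi\Xi_m)(t)^{-1}\,\omega(\gamma(tb_m))\in\Lambda_m. \]
A change of the identifications multiplies $\cL_m$ by an element of $\Delta_m$, which does not affect our statements. Put
\[ \bar\Lambda_m:=\Lambda_m\big/\bigl(p^k,\ (\sigma_\ell-1)^2\text{ for }\ell\mid m\bigr),\qquad D_m:=\prod_{\ell\mid m}(\sigma_\ell-1). \]
The elements $D_{m'}$ with $m'\mid m$ form a basis of $\bar\Lambda_m$ over $\cO/p^k$. We let $\cL^{(m)}$ be the coefficient of $D_m$ in the image of $\cL_m$. This is the sum in the introduction, with $\log_\ell$ defined by $\Xi_\ell^{-1}=\sigma_\ell^{\log_\ell}$.

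\subsection{Products of theta series}

Let $\psi$ be a finite order Hecke character of $K$ of mixed signature. Then $\vartheta(\psi)=\sum\psi(\mathfrak a)q^{\Nm\mathfrak a}$, summed over the ideals prime to the conductor, is a newform of weight one. The same formula defines cusp forms $\vartheta(\psi\xi_m)$ and $\vartheta(\psi\xi_m^{-\tau})$ with coefficients in $\Lambda_m$. Call a character of $\Delta_m$ \emph{primitive} if it is non-trivial on each $\Delta_\ell$. Let $\omega_E$ be a N\'eron differential.

\begin{proposition}\label{theta}
There are finitely many $c_i\in\bar\Q$, positive integers $e_i,e_i'$ prime to $p$, and characters $\psi_i,\psi_i'$ of mixed signature, unramified at $p$ and satisfying $\psi_i\psi_i'=\chi$ and $\psi_i\psi_i'^{\,\tau}=\chi'^{-1}$, with the following property. For sufficiently divisible $N_0$ there is a morphism $\varphi:X_1(N_0)\to E$ such that, if we set
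\[ g_{i,m}:=V_{e_i}\vartheta(\psi_i\xi_m),\qquad h_{i,m}:=V_{e_i'}\vartheta(\psi_i'\xi_m^{-\tau}),\qquad F_m:=\sum_ic_i\,g_{i,m}h_{i,m} \]
and define $P_m\in\Lambda_m[1/p]$ by $\varphi_*(z\mapsto mz)_*F_m=P_m\,\omega_E$, then for every admissible $m$ there is $\sigma\in\Delta_m$ with
\[ \rho(P_m)=\rho(\sigma\cL_m)\qquad\text{for all primitive characters $\rho$.} \]
\end{proposition}

Note that $g_{i,m}$ and $h_{i,m}$ have inverse nebentypus characters, so $F_m$ has level $\Gamma_1(N_0)\cap\Gamma_0(m)$.

\begin{proof}
\emph{Step 1: a generating series.} Write $B=K\oplus Kj$ with $jx=x^\tau j$ and $j^2=-\nu$. Put $R_v:=\cO_{K,v}\oplus\cO_{K,v}j$. By weak approximation we may assume that $\nu>0$ and that $R_p$ is the maximal order with unit group $\cU_p$.

By Tate's lifting theorem (\cite[\S6]{Se}) there is a finite order character $\psi'$ with $\psi'/\psi'^{\,\tau}=\chi\chi'$. Its restriction to $\cO_{K,p}^\times$ factors through the norm, so after a twist by a Dirichlet character it is unramified at $p$. Put $\psi:=\chi/\psi'$. Then $\psi\psi'^{\,\tau}=\chi'^{-1}$. Both $\psi$ and $\psi'$ have mixed signature, because $\chi\chi'$ is odd.

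Choose a finite set $S$ of primes, with $p\notin S$, outside which $\nu$ is a unit, $\cU_v=R_v^\times$, and $E$, $K$, $\psi$, $\psi'$ are unramified. Consider the cycles $Z(b_0,\chi')$ with $b_0\in B_S^\times$ and with level equal to $\cU_v$ for $v\notin S$. If $S$ is large, one of them has non-zero $f$-component, by Proposition \ref{aux} and Theorem \ref{wald}. The Poincar\'e duals of their $f$-components span a $B_S^\times$-stable space. By irreducibility, this is the space of all vectors of $\Pi^\epsilon$ that are spherical outside $S$.

Shrinking $\cU_S$ multiplies all the $\cL_m$ by the same constant. So we may assume that $X_\cU$ has no elliptic points and that $\omega$ is dual to the $f$-component of a linear combination $Z'$ of these cycles. Fix a primitive $\rho$, and put $\xi:=\rho\circ\xi_m$ and $Z:=Z(b_m,\chi\xi/\xi^\tau)$. Using the intersection pairing, define
\[ \Theta:=\sum_{(n,S)=1}\langle Z,T_nZ'\rangle\,q^n. \]
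Decomposing $Z'$ into Hecke eigenvectors shows that $\Theta$ is a cusp form of weight $2$. Its $f$-isotypic part is $\rho(\cL_m)f^{[S]}$, where $f^{[S]}=\sum_{(n,S)=1}a_nq^n$.

\emph{Step 2: unfolding.} By linearity we may compute with $Z'=Z(b_0,\chi')$. Let $\phi=\prod\phi_v$ be the characteristic function of $b_m\bigl(\cU_Sb_0^{-1}\times\prod_{v\notin S}R_v\bigr)$. The intersection points of $\gamma(t_1b_m)$ with the Hecke translates of $\gamma(t_2b_0)$ correspond to the $b\in B_+^\times$, modulo units of $K$ on both sides, such that $\phi(t_1^{-1}bt_2)=1$ and $b\mathfrak c$ crosses $\mathfrak c$. Coinciding geodesics contribute nothing.

Write $b=x_0+y_0j$. Comparing endpoints, we see that $b\mathfrak c$ crosses $\mathfrak c$ exactly when $\Nm x_0>0$ and $\Nm y_0>0$. Up to a fixed sign, the intersection number is then $\sgn(x_0)\sgn(y_0)$. We have $t_1^{-1}bt_2=x+yj$ with $x=t_1^{-1}t_2x_0$ and $y=t_1^{-1}t_2^\tau y_0$. Since $\psi$ and $\psi'$ have mixed signature, the weight of this intersection point is
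\[ \sgn(x_0)\sgn(y_0)\,(\chi\xi/\xi^\tau)(t_1)^{-1}\chi'(t_2)^{-1}=(\psi\xi)(x)\,(\psi'\xi^{-\tau})(y). \]
By Hilbert's Theorem 90, the pairs $(t_1^{-1}t_2,t_1^{-1}t_2^\tau)$ are exactly the pairs of equal norm. Each ratio $\Nm x_0/\nu\Nm y_0$ that occurs comes from two double cosets $K_+^\times bK_+^\times$. By Hasse's norm theorem, a positive ratio occurs if it occurs at every finite place. Passing from the sum over $G(b_m)$ to an integral for a fixed Haar measure introduces the factor $\prod_{\ell\mid m}(\ell-1)$. Hence, up to a constant and the replacement of $q$ by a fixed power whose exponent is a rational $S$-unit,
\begin{equation}\label{unfold}
\Theta=\prod_{\ell\mid m}(\ell-1)\sum_{n_1,n_2\in\Q_{>0}}q^{n_1+n_2}\prod_vI_v,\qquad I_v=\int\phi_v(x+yj)\,(\psi\xi)(x)\,(\psi'\xi^{-\tau})(y).
\end{equation}
The integral is over the $(x,y)\in K_v^\times\times K_v^\times$ with $\Nm x/n_1=\nu\Nm y/n_2\in\Z_v^\times$. Each orbit of the group of pairs of units of equal norm has volume $1$.

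\emph{Step 3: the primes $v\nmid m$.} If $v\notin S$, then $I_v$ is the product of the $v$-parts of the $n_1$-th coefficient of $\vartheta(\psi\xi)$ and the $n_2$-th coefficient of $\vartheta(\psi'\xi^{-\tau})$.

At $S$ the character $\xi$ is trivial. Write $\phi_S(x+yj)$ as a sum of products $\phi_1(x)\phi_2(y)$, and detect the equality $\Nm x/n_1=\nu\Nm y/n_2$ with characters $\mu$ of $\prod_{v\in S}\Z_v^\times$. Finitely many $\mu$ contribute. Extend each to a Dirichlet character. The factor $\mu_S(n_2/n_1)=\prod_{v\notin S}\mu_v(n_1/n_2)$ replaces $\psi$ and $\psi'$ by $\psi\cdot\mu\circ\Nm$ and $\psi'\cdot\mu^{-1}\circ\Nm$ outside $S$. What remains at $S$ are coefficients of Tate's local zeta integrals for these two characters. These integrals are Laurent polynomials times the local $L$-factors, and they do not depend on $m$ or $\rho$.

This produces the data $c_i,\psi_i,\psi_i',e_i,e_i'$. The $e_i,e_i'$ become integers once $\Theta$ is replaced by $V_{n_0}\Theta$ for a suitable $n_0$ supported in $S$. We take $N_0$ divisible by the primes of $S$ and by all the levels that occur.

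\emph{Step 4: the primes $\ell\mid m$.} The characters $\psi_i,\psi_i',\mu$ are trivial at $\ell$. Let $\xi_1,\xi_2$ be the components of $\xi$ at $\lambda,\bar\lambda$. Then $\xi_1$ is tamely ramified, $\xi_2$ is unramified, and $\xi_1(-1)=\xi_1(\nu)=1$. If $\alpha:=\xi_2(\ell)$, the product formula gives $\xi_1(\ell)=\alpha^{-1}$.

We may take $x+yj=\smallmat{x_1}{y_1}{-\nu y_2}{x_2}$. The integrand is $\xi_1(x_1/y_2)\xi_2(x_2/y_1)$, and the support of $\phi_\ell$ is given by
\[ x_2,y_2\in\Z_\ell,\qquad\ell x_1\equiv-\nu y_2,\qquad\ell y_1\equiv x_2\pmod{\ell\Z_\ell}. \]
The integral vanishes unless $n_1+n_2\in\Z_\ell$, which we now assume. We split the domain in three.
\begin{itemize}
\item Suppose $y_2$ is a unit. This part is non-empty exactly when $n_1,n_2\in\ell^{-1}\Z_\ell$, and then the second congruence follows from the first. It has volume $1/(\ell-1)$, and the integrand is $\alpha^2\xi_2(n_1/n_2)$.
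\item Suppose $x_2$ is a unit and $y_2$ is not. This part is non-empty exactly when $n_1,n_2\in\Z_\ell$. It has volume $1/(\ell-1)$, and the integrand is $\alpha^2\xi_1(n_1/n_2)$.
\item The rest is stable under $(x_1,x_2)\mapsto(ux_1,u^{-1}x_2)$ for $u\in\Z_\ell^\times$. It contributes $0$, because $\xi_1$ is ramified.
\end{itemize}
Let $g$ and $h$ be the images of $g_{i,m}$ and $h_{i,m}$ under $\rho$. Their $U_\ell$-eigenvalues are $\alpha$ and $\alpha^{-1}$. Thus the first part contributes $\alpha^2U_\ell(gh)$ to \eqref{unfold}. The second contributes $\alpha^2g^*h^*$, where $^*$ replaces the underlying newform by the newform attached to its twist by the inverse of the $\ell$-part of its nebentypus.

By \cite[Theorem 2.1]{AL}, the Atkin--Lehner operator $W_\ell$ sends $g$ to $g^*$ times a Gauss sum divided by $\alpha\sqrt\ell$, and similarly for $h$ with $\alpha^{-1}$. The two Gauss sums belong to inverse even characters, so their product is $\ell$. Hence $g^*h^*=W_\ell(gh)$. By admissibility no other character values enter, and the operations at different primes $\ell\mid m$ commute.

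Since $U_\ell+W_\ell=\pi_{2*}$, we conclude that $\rho(\sigma)V_{n_0}\Theta=(z\mapsto mz)_*\rho(F_m)$, where $\sigma=\prod_{\ell\mid m}\xi_\ell(\bar\lambda)^{-2}$. Finally choose $\varphi$ with $\varphi_*V_{n_0}f^{[S]}\neq0$ and rescale the $c_i$.
\end{proof}

\section{Weight one forms and Galois representations}\label{wt1-sec}

\subsection{Ordinary cohomology}

Put $N':=N_0m$. Let $Y_n\subset X_n$ be the open and the compact modular curve over $\Q$ classifying elliptic curves with an embedding of $\mu_{N'p^n}$. A bar denotes base change to $\bar\Q$. Fix a place of $\bar\Q$ above $p$, and let $\wp$ be the prime of $K$ below it. Let $\Phi_p$ be a Frobenius element at this place that fixes $\mu_{p^\infty}$. Write $\breve\Z_p$ for the Witt vectors of $\bar\F_p$.

A class in $H^1(\bar X_n,\mu_{p^r})$ restricts on the Tate curve to the Kummer class of a series $G\in1+q\bar\Z_p[[q]]$. We define its $\dlog$ to be $qG'/G$ modulo $p^r$. In the limit over $r$ this is the Hodge--Tate map $H^1(\bar X_n,\Z_p(1))\to H^0(X_n,\Omega^1)\otimes\C_p$, read on $q$-expansions (\cite{Co}). It commutes with correspondences and with $G_{\Q_p}$.

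Consider the direct summands of $H^1(\bar X_n,\Z_p(1))$ and of $S_2(\Gamma_1(N'p^n),\Z_p)$ on which $U_p$ is invertible and $\langle d\rangle_p=d^{-1}$ for $d\in\mu_{p-1}$. Call them $\mathbf H_n$ and $\mathbf S_n$. The following is a case of Ohta's theorem (\cite{Oh}). We recall a proof.

\begin{proposition}\label{ohta}
Let $\mathbf H_n^0\subset\mathbf H_n$ be the kernel of $\dlog$. Then $\Phi_p$ acts as $U_p$ on $\mathbf H_n/\mathbf H_n^0$ and as $\langle p\rangle_{N'}U_p^{-1}$ on $\mathbf H_n^0$. Moreover, $\dlog$ induces an isomorphism $(\mathbf H_n/\mathbf H_n^0)\otimes\breve\Z_p\simeq\mathbf S_n\otimes\breve\Z_p$.
\end{proposition}

\begin{proof}
The space $\mathbf H_n\otimes\bar\Q_p$ is a sum of Galois representations of ordinary eigenforms, on which Frobenius at a good prime $v$ has trace $T_v$ and determinant $v\langle v\rangle$. By \cite{Wi}, $\mathbf H_n$ has a torsion-free unramified quotient of half its rank on which $\Phi_p=U_p$. The determinant gives the action on the kernel. Since an open subgroup of inertia acts on the kernel by the cyclotomic character, $\dlog$ kills it by Tate's theorem. So $\dlog$ maps the quotient to $\mathbf S_n\otimes\breve\Z_p$. The ranks agree, so it remains to prove surjectivity modulo $p$.

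A form in $\mathbf S_n$ reduces to a meromorphic differential on the Igusa curve $I$, and $U_p$ acts as the Cartier operator. The differential is fixed by a power of this operator, so its poles are simple. They lie at supersingular points, which are fixed by the $\langle d\rangle_p$. As $\mu_{p-1}$ acts non-trivially, the residues vanish. By Cartier's theorem the differential is then an $\bar\F_p$-linear combination of the $\dlog$ of $p$-torsion line bundles on $I$. Now $I$ is a component of a semistable model of $X_n$. The $\mathrm{Pic}^0$ of this model is semi-abelian, so these bundles lift to $p$-torsion bundles on $X_n$ over $\bar\Q_p$.
\end{proof}

\subsection{Torsion classes attached to theta series}

Let $g$ be one of the forms $g_{i,m}$ or $h_{i,m}$, and let $\Psi$ be the corresponding character $\psi_i\xi_m$ or $\psi_i'\xi_m^{-\tau}$. Let $\alpha,\beta$ be the roots of its Hecke polynomial at $p$. They are roots of unity independent of $m$. If $p$ is inert then $\beta=-\alpha$. If $p$ splits we take $\alpha=\Psi(\wp)$, and then $\alpha\neq\beta$ by Proposition \ref{aux}. Put $g_\alpha:=g-\beta V_pg$, and fix a unit $\Omega_g\in\breve\Z_p\otimes\cO$, independent of $m$, with $\Phi_p\Omega_g=\alpha\Omega_g$.

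\begin{proposition}\label{classes}
For each $n\geq1$ there is a class $u(g)\in H^1_c(\bar Y_n,\mu_{p^n})\otimes\Lambda_m$ such that
\begin{enumerate}
\item $G_K$ acts on $u(g)$ through $\Psi$;
\item the $T_v$ for $v\nmid N'p$ and the $\langle d\rangle_{N'}$ act as they do on $g$, and $\langle d\rangle_p$ acts as $d^{-1}$;
\item $\dlog u(g)=\alpha^{-n}(\alpha-\beta)^2\,\Omega_g\,g_\alpha$, and if $p$ splits then the $\dlog$ at a place above $\bar\wp$ is $0$.
\end{enumerate}
The construction is linear in $g$. It commutes with change of coefficients and with pull-back by degeneracy maps away from $p$.
\end{proposition}

\begin{proof}
Specializing the $\Lambda$-adic Eisenstein series gives a form of weight one on $\Gamma_1(p^n)$ whose $q$-expansion is $1$ modulo $p^n$, and on which $\langle d\rangle$ acts as $d^{-1}$ modulo $p^n$ (cf. \cite{Wi}). Multiplying by it and applying the ordinary projector, we may view $g_\alpha$ as an element of $\mathbf S_n/p^n\otimes\Lambda_m$. It has the eigenvalues in (2), and $U_pg_\alpha=\alpha g_\alpha$.

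As $\Phi_p$ and $U_p$ agree on $\Omega_gg_\alpha$, Proposition \ref{ohta} shows that this element is the $\dlog$ of a unique $y_0\in(\mathbf H_n/\mathbf H_n^0)/p^n\otimes\Lambda_m$. The operator $\Phi_p-\langle p\rangle_{N'}U_p^{-1}$ induces a map $\mathbf H_n/\mathbf H_n^0\to\mathbf H_n$ that commutes with $\Phi_p$ and the Hecke operators. Let $y$ be the image of $y_0$. It lies in the Hecke eigenspace $\mathcal M\subset\mathbf H_n/p^n\otimes\Lambda_m$ of $g_\alpha$, and
\[ \Phi_py=\alpha y,\qquad\dlog y=(\alpha-\beta)\Omega_gg_\alpha. \]

Let $\mathrm{tr}$ be the character of $\Ind\Psi$. Choose a complex conjugation $\mathbf c$ with $\Psi(\mathbf c)=1$, and let $\mathcal M^\pm$ be its eigenspaces. The polarized Cayley--Hamilton identity on $\mathbf H_n$ shows that
\[ \gamma\mathbf c+\mathbf c\gamma=\mathrm{tr}(\gamma)\,\mathbf c+\mathrm{tr}(\gamma\mathbf c)\qquad\text{on $\mathcal M$, for all $\gamma\in G_\Q$.} \]
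So the elements outside $G_K$ exchange $\mathcal M^+$ and $\mathcal M^-$. Hence $G_K$ preserves both, and by the same identity it acts on them through $\Psi$ and $\Psi^\tau$. Write $y=y^++y^-$.

If $p$ splits, $\Phi_p$ acts as $\beta$ on $\mathcal M^-$, and as $\alpha$ on $y$ and on the image of $\mathcal M$ in the unramified quotient. So $\alpha-\beta$ kills both $y^-$ and $\dlog\mathcal M^-$, and we take $\alpha^{-n}(\alpha-\beta)y^+$. If $p$ is inert then $\Phi_py^+=\alpha y^-$. So $y^+$ and $y^-$ have the same image in the unramified quotient, and we take $2\alpha^{-n}(\alpha-\beta)y^+$.

Finally, $\Ind\Psi$ is residually irreducible, because $\Psi/\Psi^\tau$ is odd. Hence $H^1_c(\bar Y_n)$ and $H^1(\bar X_n)$ agree after localization at the maximal ideal of $g$, and our class lifts canonically. The last assertion follows from the construction.
\end{proof}

\section{An explicit reciprocity law}\label{rec-sec}

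\subsection{A computation of Hilbert symbols}

Let $L/\Q_p$ be finite and unramified, and let $\zeta$ be a primitive $p^n$-th root of unity. Write the Hilbert symbol of order $p^n$ as $\zeta^{[\,\cdot\,,\,\cdot\,]}$. For a product of fields, $[\,\cdot\,,\,\cdot\,]$ denotes the sum over the factors. Sen's formula (\cite{Sen}) says that if $a\in1+p^2\cO_L[\zeta]$, $G\in\cO_L[w^{\pm1}]$ and $G(\zeta)$ is a unit, then
\begin{equation}\label{sen}
[a,G(\zeta)]=\pm p^{-n}\Tr_{L(\zeta)/\Q_p}\bigl(\log a\cdot\zeta G'(\zeta)/G(\zeta)\bigr).
\end{equation}
Here and below, the sign depends only on conventions.

\begin{lemma}\label{symbol}
Let $G,H\in1+w\cO_L[[w]]$, and put $g=wG'/G$ and $h=wH'/H$. For non-zero $x\in p^2\cO_L$, in the algebra $L(\zeta)[w]/(w^{p^n}-x)$ we have
\[ [G(w),H(\zeta w)]=\pm\Tr_{L/\Q_p}\int_0^x\Bigl(U_p^ng\cdot U_p^nh-\frac1pU_p\bigl(U_p^{n-1}g\cdot U_p^{n-1}h\bigr)\Bigr)\frac{dq}q\pmod{p^n}. \]
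\end{lemma}

\begin{proof}
Both sides depend only on finitely many coefficients of $G$ and $H$. By Dirichlet's theorem for polynomials over a finite field, we may assume that $G$ and $H$ are polynomials with unit leading coefficients whose reductions are distinct and irreducible. Their roots are then simple, and are units in unramified extensions of $L$.

Put $F=1-xw^{-p^n}$ and apply Weil reciprocity to the Milnor symbol $\{F,G(w),H(\zeta w)\}$ of $L(\zeta)(w)$. The tame symbol at $0$ is trivial because $G(0)=1$. The one at $\infty$ is trivial because $F(\infty)=1$. So the left-hand side equals
\[ \sum_{G(y)=0}[F(y),H(\zeta y)]-\sum_{H(y)=0}[F(y),G(\zeta^{-1}y)], \]
where the sums are over closed points. By \eqref{sen}, this is $\pm p^{-n}\Tr_{L(\zeta)/\Q_p}$ of
\[ \sum_{G(y)=0}\log F(y)\,h(\zeta y)+\sum_{H(y)=0}\log F(y)\,g(\zeta^{-1}y), \]
where now the sums are over all roots. This is the sum of the residues of $\log F\cdot g(w)h(\zeta w)\,dw/w$ at the poles of $g(w)h(\zeta w)$.

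At these poles $\log F=-\sum_{r\geq1}x^rw^{-rp^n}/r$. The form $w^{-rp^n}g(w)h(\zeta w)\,dw/w$ is regular at $\infty$. By the residue theorem the sum therefore equals
\[ \sum_{r\geq1}\frac{x^r}r\sum_{a+b=rp^n}g_ah_b\,\zeta^b, \]
where $g_a,h_b$ are the coefficients of $g,h$. To conclude, note that $p^{-n}\Tr_{L(\zeta)/L}\zeta^b=\mathbf 1_{p^n\mid b}-p^{-1}\mathbf 1_{p^{n-1}\mid b}$.
\end{proof}

\subsection{Construction of an Euler system}

Put $\mathbf T_m:=T_pE\otimes\Lambda_m((\chi\Xi_m)^{-1})$. Let $H^1_{\rm sing}$ be the quotient of $H^1(K\otimes\Q_p,\mathbf T_1[1/p])$ by the Bloch--Kato subspace. It has dimension $2$ over $\cO[1/p]$. Since $\Xi_m$ is trivial at $p$, a class with values in $\mathbf T_m$ has a singular part in $H^1_{\rm sing}\otimes_\cO\Lambda_m$.

\begin{theorem}\label{ES}
Let $e\in H^1_{\rm sing}$. There are a constant $C\in\cO$ and classes $z_m\in H^1(K,\mathbf T_m)$, indexed by the admissible $m$ and unramified outside $N_0mp$, such that
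\begin{enumerate}
\item the image of $z_{m\ell}$ in $H^1(K,\mathbf T_m)$ is $(a_\ell-3+\ell^{-1})z_m$;
\item the singular part of $z_m$ at $p$ is $Ce\otimes P_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: cup products.} Fix $i$, and write $g=g_{i,m}$ and $h=h_{i,m}$. Let $\alpha,\beta$ and $\alpha',\beta'$ be their roots at $p$. If $p$ splits then $\alpha\alpha'=\chi(\wp)$ and $\alpha\beta'=\chi'(\wp)^{-1}$. If $p$ is inert then $\alpha\alpha'=-\alpha\beta'=\pm1$, and we order the roots so that this sign is the same for all $i$. We also arrange that $\Omega:=\Omega_g\Omega_h$ does not depend on $i$.

Let $Y\subset X$ be the modular curves of level $\Gamma_1(N_0)\cap\Gamma_0(mp)$, with universal curve $\cE$ and universal subgroups $\mathcal C_m$ and $\mathcal C_p$. Let $\tilde Y\to Y$ be the finite \'etale cover that classifies decompositions $\cE[p^n]=\mathcal C\oplus\mathcal C'$ into cyclic subgroups, neither of which contains $\mathcal C_p$. A choice of isomorphisms $\mu_m\simeq\mathcal C_m$ and $\mu_{p^n}\simeq\cE[p^n]/\mathcal C$ makes $\cE/\mathcal C$ a point of $Y_n$.

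For a curve over $K$, write $H^*_c$ for the cohomology of its compactification with coefficients extended by zero. Geometric $H^0_c$ vanishes, so invariant classes in $H^1_c$ descend uniquely. By Proposition \ref{classes}, the pull-back of $u(g)$ thus descends to a class in
\[ H^1_c\bigl(\tilde Y_K,\ \cE[p^n]/\mathcal C\otimes\mathcal F((\psi_i\xi_m)^{-1})\bigr), \]
where $\mathcal F$ is the rank one $\Lambda_m$-local system given by the $m$-part of the nebentypus of $g$. In the same way, using $\mathcal C'$, the class $u(h)$ gives a class with coefficients in $\cE[p^n]/\mathcal C'\otimes\mathcal F^{-1}((\psi_i'\xi_m^{-\tau})^{-1})$.

Take the cup product of these two classes for the Weil pairing
\[ \cE[p^n]/\mathcal C\otimes\cE[p^n]/\mathcal C'\simeq\mathcal C'\otimes\mathcal C\longrightarrow\mu_{p^n}, \]
and push it forward to $X$. We obtain $\mathcal Z_{m,n}\in H^2(X_K,\mu_{p^n}\otimes\Lambda_m((\chi\Xi_m)^{-1}))$. This class is geometrically trivial, since $\chi\not\equiv1\pmod\p$. So it gives an element of $H^1(K,J[p^n]\otimes\Lambda_m((\chi\Xi_m)^{-1}))$, where $J$ is the Jacobian of $X$.

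The construction spreads out over $\cO_K[1/N_0mp]$. Modulo any fixed power of $p$, these elements therefore lie in a finite group. Let $\mathcal Z_m$, with values in $T_pJ\otimes\Lambda_m((\chi\Xi_m)^{-1})$, be their limit along a fixed non-principal ultrafilter on the integers $n$.

\emph{Step 2: norm relations.} The characters involved are trivial above $\ell$. So $g_{i,m\ell}$ maps to $g-V_\ell g$ under $\Lambda_{m\ell}\to\Lambda_m$, and $T_\ell g=2g$. The same holds for $h$. Identify the coefficient sheaves on the two sides of the Hecke correspondence by the universal $\ell$-isogeny. This identification differs from the one given by $q$-expansions by $\langle\ell\rangle$, which acts as $\ell^{-1}$ on our classes. Therefore
\[ \pi_2^*u(g)=u(V_\ell g),\qquad\pi_{2*}\pi_1^*u(g)=2\ell\,u(g), \]
and likewise for $h$. The isogeny multiplies the Weil pairing by $\ell$. By the projection formula,
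\[ \pi_{2*}\bigl((\pi_1^*-\pi_2^*)u(g)\cup(\pi_1^*-\pi_2^*)u(h)\bigr)=\Bigl(T_\ell-2-2+\frac{\ell+1}\ell\Bigr)\bigl(u(g)\cup u(h)\bigr). \]
Fix $\iota\in\{0,1\}$ and push $\mathcal Z_m$ forward to $E$ by $\varphi\circ(z\mapsto mp^\iota z)$. The resulting classes satisfy (1).

\emph{Step 3: the singular part.} Fix a finite unramified extension $L$ of $K_\wp$ over which all the $\psi_i,\psi_i'$ are trivial and the $\Omega_g,\Omega_h$ are defined. For non-zero $x\in p^2\cO_L$, the Tate curve $\mathbb G_m/x^\Z$ with $\mathcal C_m=\mu_m$ and $\mathcal C_p=\mu_p$ is a point of $Y(L)$, which we again call $x$. Its fibre in $\tilde Y$ is the spectrum of $L(\zeta)[w]/(w^{p^n}-x)$, with $\mathcal C=\langle w\rangle$ and $\mathcal C'=\langle\zeta w\rangle$.

The two quotients are the Tate curves with parameters $w$ and $\zeta w$. The Weil pairing becomes $\zeta\otimes\zeta\mapsto\zeta^{\pm1}$. Our two classes vanish at the cusp, so on the Tate curve they are $\Lambda_m$-linear combinations of Kummer classes of series in $1+w\cO_L[[w]]$. By Lemma \ref{symbol} and Proposition \ref{classes}(3), the local invariant of $x^*\mathcal Z_{m,n}$ is congruent modulo $p^n$ to
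\begin{equation}\label{inv}
\pm(\alpha-\beta)^2(\alpha'-\beta')^2\Tr_{L/\Q_p}\Bigl(\Omega\int_0^xF^\sharp_i\,\frac{dq}q\Bigr),\qquad F_i^\sharp:=\Bigl(1-\frac{U_p}{p\alpha\alpha'}\Bigr)(g_\alpha h_{\alpha'}).
\end{equation}
By \cite{Li}, this invariant is, up to sign, the Tate pairing of our class with the point $(x)-(\infty)$ of $J(L)$. Such points generate an open subgroup. Passing to the limit, we see that the pairing of $\mathcal Z_m$ with any point of $J(L)$ is given by \eqref{inv}, with the integral replaced by the logarithm attached to $F_i^\sharp$. If $p$ splits, the same computation shows that the pairing at $\bar\wp$ is zero.

\emph{Step 4: the Euler factor at $p$.} Put $s=\beta\beta'$ and $t=\alpha\beta'+\beta\alpha'$. These do not depend on $i$ or $m$, and $\alpha\beta\alpha'\beta'=1$. For the degeneracy maps at $p$, the projection formula gives
\begin{align*}
\pi_{1*}(g_\alpha h_{\alpha'})&=\bigl(p-1+s(T_p/p-t)\bigr)gh,\\
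\pi_{2*}(g_\alpha h_{\alpha'})&=\bigl(T_p-t-s+s/p\bigr)gh.
\end{align*}
The number $a_p-t-s+s/p$ is non-zero, because it is not an algebraic integer. So the $f$-isotypic part of $g_\alpha h_{\alpha'}$ is obtained from that of $gh$ by an operator $a+bV_p$, where $(a,b)\neq(0,0)$ is independent of $i$ and $m$. The same is true of $F_i^\sharp$, since the eigenvalues of $U_p$ on the $f$-isotypic part have absolute value $\sqrt p$. Hence for one of the two values of $\iota$, the push-forward of $F_i^\sharp$ to $E$ is a constant times that of $gh$, and the constant is independent of $i$.

Now sum over $i$ with the weights $c_i(\alpha-\beta)^{-2}(\alpha'-\beta')^{-2}$ and clear denominators. We get classes that satisfy (1). Their pairing with $Q\in E(L)$ at $\wp$ is a constant times $\Tr_{L/\Q_p}(\Omega\log_EQ)\cdot P_m$.

If all the $P_m$ vanish, the theorem holds with $z_m=0$. Otherwise, since restriction to $L$ is injective on singular quotients, the singular parts of our classes are $e_1\otimes P_m$ for a fixed non-zero $e_1\in H^1_{\rm sing}$. Repeat the construction with $\bar\wp$ if $p$ splits, or with the other sign of $\alpha\alpha'$ if $p$ is inert. This gives a second vector $e_2$. In the split case $e_1$ and $e_2$ are supported at different primes. In the inert case the two elements $\Omega$ have opposite Frobenius eigenvalues. So $e_1$ and $e_2$ form a basis, and a linear combination of the two systems satisfies (2).
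\end{proof}

\section{Arithmetic results and consequences}\label{descent-sec}

\subsection{Selmer modules}

Let $\zeta_\chi$ generate the image of $\chi$. Put $\W_0:=\Z_p[\zeta_\chi+\zeta_\chi^{-1}]$, with uniformizer $\varpi$. By Assumption \ref{ass}(3), the algebra
\[ \varrho:=\W_0[X]/\bigl(X^2-(\zeta_\chi+\zeta_\chi^{-1})X+1\bigr) \]
is \'etale over $\W_0$. In particular $\W/\W_0$ is unramified. Multiplication by $X$ and conjugation make $\varrho$ a model of the dihedral representation $\Ind\chi$. It is self-dual for the norm form, and $\Z_p[G_\Q]$ maps onto $\End_{\W_0}(\varrho)$.

Fix $k$ and put
\[ T:=T_pE\otimes\varrho,\qquad R:=\W_0/p^k,\qquad A:=T/p^kT,\qquad\bar A:=T/\varpi T. \]
As $p\geq5$, the image of $G_\Q$ on $T_pE$ is $\GL_2(\Z_p)$, and $\SL_2(\Z_p)$ is perfect. It follows that $\Z_p[G_\Q]$ maps onto $\End_R(A)$. A subscript $\cO$ denotes extension of scalars from $\W_0$. By Shapiro's lemma, $H^1(\Q,A)_\cO=H^1(K,E[p^k]\otimes\cO(\chi^{-1}))$. The local Tate pairings on the groups $H^1(\Q_v,A)$ are perfect and symmetric.

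Let $\ell$ be admissible, and choose a Frobenius element $\Phi_\ell$ with $\Xi_\ell(\Phi_\ell)=1$. The elementary divisors of $\Phi_\ell-1$ on $T_pE$ are $1$ and $p^k$. Hence
\[ H^1(\Q_\ell,A)=H^1_{\rm fin}\oplus H^1_{\rm tr},\qquad H^1_{\rm fin}=A/(\Phi_\ell-1)A,\qquad H^1_{\rm tr}=\Hom(\Delta_\ell,A^{\Phi_\ell=1}). \]
Both summands are isotropic and free of rank $2$ over $R$. Let $\fin_\ell$ and $\partial_\ell$ be the two projections. Call an isomorphism $J_\ell:H^1_{\rm fin}\to H^1_{\rm tr}$ \emph{alternating} if $\langle x,J_\ell x\rangle=0$ for all $x$. Such an isomorphism is unique up to a unit.

Modulo torsion, $H^1(\Q_p,T)$ is a unimodular lattice of rank $4$, and the Bloch--Kato subgroup $\cP$ is maximal isotropic. Fix a primitive vector $e\in H^1(\Q_p,T)/\cP$. Let $\cP^+$ be the inverse image of $\W_0e$, and let $\cP^-$ be its orthogonal complement. Then $\cP^+/\cP^-$ is a hyperbolic plane. One of its isotropic lines is $\cP/\cP^-$, and we call the other $\cP'/\cP^-$. Let $\partial_p:\cP^+\to\W_0$ be the coefficient of $e$. We keep the same notation for the images of these modules in $H^1(\Q_p,A)$.

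For admissible $m$ define $\cS(m)$, $\cS'(m)$ and $\cS^+(m)$ in $H^1(\Q,A)$ by the following local conditions:
\begin{itemize}
\item $\cP$, $\cP'$ and $\cP^+$, respectively, at $p$;
\item $H^1_{\rm tr}$ at the primes dividing $m$;
\item the image of $H^1(\Q_v,T)$ at every other prime $v$.
\end{itemize}
The conditions defining $\cS(m)$ and $\cS'(m)$ are self-dual. All the conditions are cartesian, so the $\varpi$-torsion submodules, which we denote by a bar, are the corresponding Selmer groups of $\bar A$. Likewise $\cS(1)\otimes\W=\Sel_{\p^\infty}(E,\chi)[p^k]$. See \cite[\S\S3.5 and 3.7]{MR} for these facts.

\begin{lemma}\label{cheb}
Let $\mathcal M\subset H^1(\Q,A)$ be a finite submodule, and let $\theta:\mathcal M\to R^2$ be $R$-linear. Given finitely many admissible integers $m$, there are infinitely many primes $\ell$ such that each $m\ell$ is admissible, $\mathcal M$ is unramified at $\ell$, and $\fin_\ell|_{\mathcal M}=\theta$ in some basis of $H^1_{\rm fin}$.
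\end{lemma}

\begin{proof}
For a prime $\lambda'$ of $K$ above a divisor of $m$, the condition $\xi_\ell(\lambda')=1$ says that a generator of $\lambda'\cO_K[1/N_0p]$ is a $p^{2k}$-th power modulo $\lambda$. So all the conditions on $\ell$, except the one on $E(\F_\ell)$, hold if $\ell$ splits completely in a suitable solvable Galois extension $F_0/\Q$ containing $H_c(\mu_{p^{2k}})$.

Put $F=F_0(E[p^{k+1}])$. Then $\Gal(F/F_0)=\SL_2(\Z/p^{k+1})$. Its element $-1$ is central in $\Gal(F/\Q)$ and acts as $-1$ on $A$, so $\mathcal M$ injects into $\Hom(G_F,A)$. The image of the evaluation map $G_F\to\Hom_R(\mathcal M,A)$ is stable under $\End_R(A)$. Hence it is $\mathcal N\otimes A$ for some $\mathcal N\subset\Hom_R(\mathcal M,R)$, and injectivity forces $\mathcal N$ to be the whole dual.

Choose $\gamma\in G_{F_0}$ acting on $E[p^{k+1}]$ as $\smallmat11{p^k}{1+p^k}$. After multiplying $\gamma$ by an element of $G_F$, we may assume that evaluation at $\gamma$ is the map $\theta:\mathcal M\to A/(\gamma-1)A\simeq R^2$. Now apply Chebotarev's theorem.
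\end{proof}

\subsection{The Kolyvagin system}

The precise form of Theorem \ref{rec-intro} is the following.

\begin{theorem}\label{KS}
There are a constant $C\in\cO$, alternating isomorphisms $J_\ell$ and classes $\kappa(m)\in\cS^+(m)_\cO$, indexed by the admissible $m$, such that
\[ \partial_p\kappa(m)=C\cL^{(m)},\qquad\partial_\ell\kappa(m)=J_\ell\fin_\ell\kappa(m/\ell)\quad\text{for }\ell\mid m. \]
\end{theorem}

\begin{proof}
Take $C$ and $z_m$ from Theorem \ref{ES}, for the vector $e$ fixed above. Put $\bar{\mathbf T}_m=\mathbf T_m\otimes\bar\Lambda_m$. No subquotient of this module has non-zero $G_K$-invariants. On $T_pE$ we have
\begin{equation}\label{euler}
a_\ell-3+\ell^{-1}\equiv-\det(\Phi_\ell-1)\pmod{p^{2k}},\qquad\det(\Phi_\ell-1)\in p^k\Z_p^\times.
\end{equation}
So the image of $z_m$ in $H^1(K,\bar{\mathbf T}_m)$ vanishes modulo each $\sigma_\ell-1$. The intersection of the ideals $(\sigma_\ell-1)$ is $D_m\bar\Lambda_m\simeq\cO/p^k$. Hence this image is $D_m\kappa(m)$ for a unique $\kappa(m)\in H^1(\Q,A)_\cO$. This class is unramified outside $N_0mp$.

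At the primes dividing $N_0p$ the character $\Xi_m$ is trivial. There $\kappa(m)$ is the reduction of a coefficient of $z_m$, so it satisfies the local conditions. Moreover $CP_m\in\Lambda_m$, and its image in $\bar\Lambda_m$ is $D_m\,\partial_p\kappa(m)$.

By Proposition \ref{theta}, $C(\sigma^{-1}P_m-\cL_m)$ is killed by all primitive characters. So it lies in the ideal generated by the norm elements $N_\ell$ of the groups $\Delta_\ell$, since the quotient by this ideal is $\cO$-free. Each $N_\ell$ is zero in $\bar\Lambda_m$, and $\sigma D_m=D_m$ there. Hence $\partial_p\kappa(m)=C\cL^{(m)}$.

Now let $\ell\mid m$, and work at $\lambda$. The cohomology of inertia in degree one with values in $\mathbf T_m$ is $\mathbf T_{m/\ell}(-1)$, which has no Frobenius invariants. So $z_m$ is represented by a cocycle $z$ that vanishes on inertia. Its values on the decomposition group are fixed by inertia, so they lie in $N_\ell\mathbf T_m$.

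Represent $z_{m/\ell}$ by a cocycle $z'$ with reduction $D_{m/\ell}\kappa'$, where $\kappa'$ represents $\kappa(m/\ell)$. Modulo $\sigma_\ell-1$, the cocycle $z-(a_\ell-3+\ell^{-1})z'$ is the coboundary of some $a\in\mathbf T_{m/\ell}$. Evaluating at $\Phi_\ell$ and using \eqref{euler}, we get $(\Phi_\ell-1)a\equiv\det(\Phi_\ell-1)z'(\Phi_\ell)\pmod{p^{2k}}$. In terms of the adjugate matrix, this gives
\[ a\equiv\adj(\Phi_\ell-1)\,z'(\Phi_\ell)\pmod{p^k}. \]

Let $\kappa$ represent $\kappa(m)$. In $\bar{\mathbf T}_m$ the cocycle $z-D_m\kappa$ is the coboundary of some $b$. We have $b\equiv a$ modulo $\sigma_\ell-1$, because there are no global invariants. On the decomposition group $z$ reduces to zero, so $D_m\kappa(\gamma)=-(\gamma-1)b$ there. Taking $\gamma=\Phi_\ell$ gives $\kappa(\Phi_\ell)\in(\Phi_\ell-1)(E[p^k]\otimes\cO)$, so $\kappa$ is transverse. Taking for $\gamma$ an element of inertia that acts as $\sigma_\ell$ gives
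\[ \kappa(\gamma)=-\adj(\Phi_\ell-1)\,\kappa'(\Phi_\ell). \]
The adjugate induces an isomorphism $E[p^k]/(\Phi_\ell-1)\simeq E[p^k]^{\Phi_\ell=1}$ of cyclic groups. At $\bar\lambda$ we get the same formula with the opposite sign, since $\Xi_\ell^\tau=\Xi_\ell^{-1}$. The local pairing matches the summand at $\lambda$ with the summand at $\bar\lambda$. Because of the opposite signs, the resulting isomorphism $J_\ell$ is alternating.
\end{proof}

\subsection{Linear algebra}

Put $\rk(m):=\dim\bar\cS(m)$ and $\rk'(m):=\dim\bar\cS'(m)$. By Poitou--Tate duality, the image of $\bar\cS^+(m)$ in the residual hyperbolic plane at $p$ is an isotropic line. So $\rk'(m)=\rk(m)\pm1$. Global reciprocity also shows that
\begin{equation}\label{drop}
\text{if $\fin_\ell$ has rank $2$ on $\bar\cS(m)$, then }\bar\cS(m\ell)=\bar\cS(m)\cap\ker\fin_\ell.
\end{equation}

\begin{lemma}\label{pfaff}
The parity of $\rk(m)$ does not depend on $m$. Suppose it is even. Then $\cS(m)$ is a sum of two isomorphic modules, and $\len\cS'(m)=\len R+2b$ for an integer $b\geq0$. The module $\cK(m):=\varpi^b\cS'(m)$ is cyclic, and
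\[ \partial_p\cK(m)=\varpi^{\frac12\len\cS(m)}R,\qquad\partial_\ell\cK(m\ell)_\cO=J_\ell\fin_\ell\cK(m)_\cO. \]
If $\cS(m)=0$ then $\cK(m)=\cS^+(m)\simeq R$.
\end{lemma}

\begin{proof}
Suppose that $\rk(m)$ is even. By Lemma \ref{cheb} and \eqref{drop}, $m$ has an admissible multiple $m^*$ with $\cS(m^*)=0$. Let $\mathcal R$ be obtained from $\cS^+(m^*)$ by dropping the conditions at the primes dividing $m^*$. By Poitou--Tate duality, its image in
\[ \cP^+/\cP^-\oplus\bigoplus_{\ell\mid m^*}H^1(\Q_\ell,A) \]
is its own orthogonal complement.

Let $I$ be an index set with one index $0$ for $p$ and two indices for each $\ell\mid m^*$. The map $(\partial_p,(\fin_\ell)_\ell):\mathcal R\to R^I$ has kernel $\cS(m^*)=0$, so it is bijective by a count of lengths. The dual coordinates are then given by a matrix $\mathbf M$, which is alternating by isotropy.

Let $I(m)$ be the set of indices attached to the primes dividing $m^*/m$, and put $I'(m)=I(m)\cup\{0\}$. Then $\cS(m)$ and $\cS'(m)$ are the kernels of the principal submatrices $\mathbf M_{I(m)}$ and $\mathbf M_{I'(m)}$. The same holds for every divisor of $m^*$, so $\rk(1)$ is even. By symmetry, if $\rk'(m)$ is even then so is $\rk'(1)$. This proves the first claim.

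An alternating matrix over $R$ is equivalent to a sum of blocks $\varpi^{b_i}\smallmat01{-1}0$, with one more zero row and column if its size is odd. This gives the assertions on the shape of $\cS(m)$ and $\cS'(m)$. It also shows that $\Pf\mathbf M_{I(m)}$ generates $\varpi^{\frac12\len\cS(m)}R$, and that $\cK(m)$ is generated by the vector of Pfaffian minors, taken with alternating signs,
\[ v(m)=\bigl(\pm\Pf\mathbf M_{I'(m)\smallsetminus\{i\}}\bigr)_{i\in I'(m)}. \]
Its coordinate at $0$ gives the formula for $\partial_p\cK(m)$.

Next take $m^*$ divisible by $m\ell$, and let $i,i'$ be the indices of $\ell$. Put $P=\Pf\mathbf M_{I'(m\ell)\cup\{i\}}$ and $P'=\Pf\mathbf M_{I'(m\ell)\cup\{i'\}}$. Expanding a Pfaffian along a row shows that the coordinates of $\mathbf Mv(m\ell)$ at $i,i'$ are $\pm(P,P')$. Those of $v(m)$ are $\pm(P',-P)$. This is the second formula. For the last assertion take $m^*=m$.
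\end{proof}

\begin{lemma}\label{minimum}
Suppose that $\cS(1)\simeq\bigoplus_i(\W_0/\varpi^{b_i})^2$ with $b_1\geq b_2\geq\cdots$. The minimum of $\len\cS(m)$ over the admissible $m$ with at most $r$ prime factors is $2\sum_{i>r}b_i$.
\end{lemma}

\begin{proof}
The module $\cS(m)$ contains the kernel of a map $\cS(1)\to R^{2r}$. This gives the lower bound. For the upper bound it suffices to show that, whenever $\cS(m)\neq0$, one more prime can remove its two largest elementary divisors.

In the notation of the previous proof, choose a basis of $R^{I(m)}\subset\mathcal R$ in which $\mathbf M_{I(m)}$ is in block form. This gives $\cS(m)=\mathcal N_1\oplus\mathcal N_2$, where $\mathcal N_1$ comes from a block with the largest kernel. Choose $\ell$ such that $\fin_\ell$ on $R^{I(m)}$ is the projection to that block. Then $\mathcal N_2\subset\cS(m\ell)$, and by \eqref{drop} it contains $\bar\cS(m\ell)$.

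For $x\in\cS(m\ell)$, consider the vector in $R^{I(m)}$ formed by its finite parts at the primes dividing $m^*/m$. Apply global reciprocity to $x$ and the basis vectors of the other blocks, which are trivial at $\ell$. It shows that the projection of this vector to the other blocks lies in $\mathcal N_2$. We get a retraction $\cS(m\ell)\to\mathcal N_2$. It is injective on the socle, so $\cS(m\ell)=\mathcal N_2$.
\end{proof}

\subsection{Rigidity}

\begin{theorem}\label{rigid}
If $\rk(1)$ is even, there is an ideal $\mathfrak d\ni p^k$ of $\cO$ such that $\cO\kappa(m)=\mathfrak d\,\cK(m)_\cO$ for all admissible $m$. If $\rk(1)$ is odd, then $\partial_p\kappa(m)=0$ for all $m$.
\end{theorem}

\begin{proof}
Suppose that $\rk(1)$ is even.

\emph{Step 1: $\kappa(m)\in\cK(m)_\cO$.} We use induction on $\rk(m)$. If $\rk(m)=0$, this follows from Lemma \ref{pfaff}. Otherwise, let $\theta:\cS^+(m)\to R$ be a linear form that kills $\cK(m)$ and does not kill $\bar\cS(m)$. Since $R$ is self-injective, $\theta$ is the first coordinate of a map to $R^2$ that has rank $2$ on $\bar\cS(m)$. Realize this map as $\fin_\ell$. By \eqref{drop} and induction,
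\[ J_\ell\fin_\ell\kappa(m)=\partial_\ell\kappa(m\ell)\in\partial_\ell\cK(m\ell)_\cO=J_\ell\fin_\ell\cK(m)_\cO. \]
So $\theta(\kappa(m))=0$. The cyclic module $\cK(m)$ does not contain $\bar\cS(m)$. Hence the forms $\theta$ considered are the complement of a proper subgroup in the annihilator of $\cK(m)$. They therefore generate this annihilator, and the claim follows.

\emph{Step 2: reduction to the free case.} Say that $m$ \emph{has index $\mathfrak d$} if $p^k\in\mathfrak d$ and $\cO\kappa(m)=\mathfrak d\,\cK(m)_\cO$. Call $m$ \emph{free} if $\cK(m)\simeq R$. A free $m$ has a unique index, and $\cS'(m)=\cK(m)$. Theorem \ref{KS} and Lemma \ref{pfaff} give two rules.
\begin{enumerate}
\item[(a)] If $\fin_\ell$ is injective on $\cK(m)$ and $m\ell$ has index $\mathfrak d$, then $m$ has index $\mathfrak d$.
\item[(b)] If one of $\fin_\ell\cK(m)$ and $\partial_\ell\cK(m\ell)$ is isomorphic to $R$, then $m$ and $m\ell$ are both free and have the same index.
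\end{enumerate}
When $\rk(m)>0$, we can choose $\fin_\ell$ to be injective on $\cK(m)$ and of rank $2$ on $\bar\cS(m)$. By (a) and induction, every $m$ shares an index with a free integer.

\emph{Step 3: any two free integers $m_1,m_2$ have the same index.} We use induction on the number of primes dividing exactly one of them. Say $\ell\mid m_1$ and $\ell\nmid m_2$. Let $x_i$ generate $\bar\cS'(m_i)$. If $\partial_\ell x_1\neq0$, then by (b) we may replace $m_1$ by $m_1/\ell$.

Otherwise $x_1$ is trivial at $\ell$. By Poitou--Tate duality there is a class $x\in H^1(\Q,\bar A)$ that is non-trivial at $\ell$ and satisfies the conditions of $\bar\cS'(m_1)$ elsewhere. It is independent of $x_1$. Choose $\ell'$ such that $\fin_{\ell'}x_1$ and $\fin_{\ell'}x$ are independent and $\fin_{\ell'}x_2\neq0$. By (b), each $m_i\ell'$ is free with the same index as $m_i$, and a generator $x'$ of $\bar\cS'(m_1\ell')$ has $\partial_{\ell'}x'\neq0$.

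Reciprocity for $x'$ and $x_1$ shows that $\partial_{\ell'}x'$ is orthogonal to $\fin_{\ell'}x_1$. So it is not orthogonal to $\fin_{\ell'}x$. Reciprocity for $x'$ and $x$ then gives $\partial_\ell x'\neq0$. By (b) we may replace $(m_1,m_2)$ by $(m_1\ell'/\ell,m_2\ell')$. This completes the induction.

Finally, suppose that $\rk(1)$ is odd. Exchange the roles of $\cP$ and $\cP'$ in Lemma \ref{pfaff} and in Step 1. We get $\kappa(m)\in\cS(m)_\cO$, so $\partial_p\kappa(m)=0$.
\end{proof}

\subsection{Proof of the structure theorem}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{bound}]
The integer $\rk(1)$ is the dimension of the $\p$-torsion of $\Sel_{\p^\infty}(E,\chi)$, so it does not depend on $k$. If it were odd, Theorems \ref{KS} and \ref{rigid} would give $C\cL^{(m)}=0$ for all $k$ and $m$. Then every $d_r$ would be infinite. So it is even. Applying Lemma \ref{pfaff} for all $k$, we get
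\[ \Sel_{\p^\infty}(E,\chi)\simeq\bigoplus_{i\geq1}(\W/\p^{b_i})^2,\qquad\infty\geq b_1\geq b_2\geq\dots\geq0, \]
where $\W/\p^\infty$ stands for $\W[1/p]/\W$ and almost all $b_i$ are zero.

Let $\mathfrak d_k$ be the ideal of Theorem \ref{rigid}. Apply $\partial_p$ to the equality in that theorem, and use Theorem \ref{KS} and Lemma \ref{pfaff}. For every $k$-admissible $m$ we obtain
\[ \min\bigl(\ord p^k,\ \ord C+\ord\cL^{(m)}\bigr)=\min\bigl(\ord p^k,\ \ord\mathfrak d_k+\tfrac12\len\cS(m)\bigr). \]
Take the minimum over the $m$ with at most $r$ prime factors, using Lemma \ref{minimum}, and then the lower limit over $k$. This gives
\[ d_r=d+\sum_{i>r}b_i,\qquad\text{where }d:=\liminf_{k\to\infty}\ord\mathfrak d_k-\ord C. \]
For large $r$ this reads $d=d_\infty$, which is finite by hypothesis and non-negative by definition. So $b_i=\infty$ exactly for $i\leq r_0$, and $b_{r+1}=d_r-d_{r+1}$ for $r\geq r_0$. This proves the theorem. The corollary is the case $r=0$ of the last formula.
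\end{proof}

\subsection{Applications}\label{applications}

The case of a unit algebraic part recovers the vanishing results of \cite{LRV}, without their conjecture and with no condition on the factorization of $N$. Assumption \ref{ass} is no longer imposed.

\begin{corollary}
Let $E_{/\Q}$ have no complex multiplication, and let $c$ be prime to $N$.
\begin{enumerate}
\item If $\chi$ is a character of $G_c$ with $L_K(E,\chi,1)\neq0$, then $\Sel_{\p^\infty}(E,\chi)=0$ for all but finitely many $\p$. In particular $E(H_c)^\chi=0$.
\item If $K\subset K'\subset H_c$ and $L_{K'}(E,1)\neq0$, then $\Sel_p(E/K')=0$ for all but finitely many $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\chi^2=1$, then $\Ind\chi$ is a sum of two characters of order at most $2$. In this case (1) is Kolyvagin's finiteness theorem (\cite{Ko0}) for the two corresponding twists of $E$. If $\chi^2\neq1$, Theorem \ref{wald} gives a pair $(\cU,\omega)$ with $\cL\neq0$. For almost all $\p$, Assumption \ref{ass} and the condition on $\cU_p$ in \S\ref{cycles} hold, and $d_0=0$. Theorem \ref{main} then gives (1). For (2), take $p\nmid[K':K]$, and decompose both the $L$-function and the Selmer group according to the characters of $\Gal(K'/K)$.
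\end{proof}

\end{document}
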